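\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,a4wide,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mod}{\mathfrak{M}}
\newcommand{\OM}{\Omega\mathfrak{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\hyp}{\mathrm{hyp}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\re}{Re}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\title[A converse to the Prym construction]{Teichm\"uller curves in genus three and genus two: a converse to the Prym construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
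We prove that every non-arithmetic Veech surface in $\OM(2,2)^{\odd}$ or $\OM(2,1,1)$ is a Prym eigenform, with no assumption on its trace field. It follows that these two strata contain no primitive Teichm\"uller curve. In the principal stratum of genus three, a non-arithmetic Veech surface is a Prym eigenform unless it is non-hyperelliptic with Lyapunov spectrum $(1,\frac12,\frac12)$. As an application we determine the non-arithmetic Teichm\"uller curves in $\Mod_2$ generated by quadratic differentials, which completes the list obtained by McMullen for Abelian differentials.

The proof has two ingredients. A degree computation produces a cusp with two homologous cylinders. The first terms of the periods at this cusp then force an involution.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A translation surface $(X,\omega)$ whose stabilizer in $\SL(2,\R)$ is a lattice is called a {\it Veech surface}, and its orbit projects to a {\it Teichm\"uller curve} in $\Mod_g$. It is {\it arithmetic} if its trace field is $\Q$, and {\it primitive} if it does not cover a translation surface of lower genus. In genus two the primitive curves are known: they are the Weierstrass curves of non-square discriminant in $\OM(2)$, and the curve of the regular decagon~\cite{Cal,Mc1,Mc2,Mc3}. \medskip

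In genus three the main source of examples is McMullen's Prym construction~\cite{Mc4}. Call $(X,\omega)$ a {\it Prym form} if $X$ has an involution $\rho$ with $\rho^*\omega=-\omega$ and $X/\rho$ of genus one. A Veech surface which is a Prym form is a Prym eigenform. Those with a single zero give infinitely many primitive curves, classified by Lanneau and Nguyen~\cite{LN}. Only finitely many other primitive curves exist in genus three~\cite{BHM,EFW,AN}, but the finiteness proofs do not list them. One difficulty is that a quadratic trace field only provides a map from $X$ to an elliptic curve, of unknown degree. For Prym forms this degree is two, and the known classification results for quadratic fields take that as a hypothesis. We remove the hypothesis in two strata.

\begin{Theorem}\label{theo:main}
Every non-arithmetic Veech surface in $\OM(2,2)^{\odd}$ or $\OM(2,1,1)$ is a Prym eigenform. Consequently neither stratum contains a primitive Teichm\"uller curve. More precisely:
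\begin{enumerate}
\item every Veech surface in $\OM(2,1,1)$ is arithmetic;
\item every non-arithmetic Veech surface in $\OM(2,2)^{\odd}$ is an unramified double cover of a Veech surface in $\OM(2)$.
\end{enumerate}
\end{Theorem}

The method applies to the principal stratum as well, with one exception.

\begin{Theorem}\label{theo:principal}
Let $(X,\omega)\in\OM(1,1,1,1)$ be a non-arithmetic Veech surface. Then either it is a Prym eigenform, or $X$ is non-hyperelliptic, has no pair of homologous cylinders, and has Lyapunov spectrum $(1,\frac12,\frac12)$.
\end{Theorem}

\begin{Remark}
These results fall short of a full classification in genus three. We do not know whether the second alternative of Theorem~\ref{theo:principal} occurs. Our argument also says nothing about $\OM(4)$, $\OM(3,1)$ and $\OM(2,2)^{\hyp}$, where two cylinders are never homologous.
\end{Remark}

\subsection*{Quadratic differentials in genus two}

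Teichm\"uller curves can also be generated by quadratic differentials which are not squares, and McMullen's classification in $\Mod_2$ does not cover these. Vasilyev~\cite{Vas} proved that they are arithmetic unless all four zeros are simple, and he built a non-arithmetic example with simple zeros out of a Weierstrass curve. We show that all examples come from Weierstrass curves.

\begin{Theorem}\label{theo:genus2}
Let $q$ be a holomorphic quadratic differential on a curve $Y$ of genus two, and assume that $q$ is not a square. Then $(Y,q)$ generates a non-arithmetic Teichm\"uller curve if and only if it can be written
$$
Y:\ y^2=x^3p(x+x^{-1}),\qquad q=\frac{x\,dx^2}{y^2},
$$
where $p$ is a cubic polynomial and $ds/\sqrt{(s^2-4)p(s)}$ is a non-arithmetic Veech surface in $\OM(2)$.
\end{Theorem}

These curves, the Weierstrass curves of non-square discriminant and the decagon curve are therefore all the non-arithmetic Teichm\"uller curves in $\Mod_2$.

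\subsection*{Earlier work}

The closest results are due to Lanneau and M\"oller~\cite{LM} and to Boulanger and Freedman~\cite{BF}. With computer assistance, they proved that the {\it Prym loci} of $\OM(2,1,1)$ and $\OM(2,2)^{\odd}$ contain no primitive Teichm\"uller curve. We use this only to pass from the first sentence of Theorem~\ref{theo:main} to the rest of it. For cubic trace fields, finiteness was proved in~\cite{BM,BHM}. Curves whose trace field has degree $g$ have been studied in hyperelliptic components by Winsor~\cite{Win} and Lee~\cite{Lee1,Lee2}.

Several of our tools are borrowed. We rely on M\"oller's splitting and torsion theorems~\cite{Mo1,Mo2}, and on the sums of Lyapunov exponents found by Chen and M\"oller~\cite{CM}. The idea of controlling eigenforms at the zeros of $\omega$ by degrees of line bundles comes from~\cite{YZ,BHM}. Our equations of order zero are a form of the cross-ratio equations of~\cite{BM}, and the passage from torsion to ratios of sines is McMullen's~\cite{Mc3}. Expansions in plumbing parameters are classical~\cite{Yam}, and were applied to zero Lyapunov exponents in genus three in~\cite{ABN}.

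\subsection*{Outline}

The proof goes as follows.
\begin{enumerate}
\item The Hodge bundle of the Teichm\"uller curve is a sum of three line bundles, generated by $\omega$ and two other forms $\alpha,\eta$. Their degrees severely restrict how the values of $\alpha$ and $\eta$ at the zeros of $\omega$ can vary. \smallskip
\item The same degrees show that some cusp has two homologous cylinders. These cut the surface into two {\it sides} of genus one. \smallskip
\item If one side is a smooth elliptic curve, an expansion of $\alpha$ to third order gives that side an extra symmetry, which extends to a Prym involution. \smallskip
\item If both sides are singular, we compare the limits of the periods with their first variation. For double zeros this shows that the function $(u-u^{-1})\log\left|\frac{u+1}{u-1}\right|$, where $u$ is a ratio of circumferences, has the same value on the two sides. The function is monotone, so the sides are isomorphic, and a Prym involution exchanges them. Simple zeros are handled in a similar way. \smallskip
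\item The first variation vanishes for one value of the relative twist of the two cylinders. There we use arithmetic instead.
\end{enumerate}

\subsection*{Reader's guide}

Section~\ref{sec:background} contains the background, step (1), and the two technical theorems. Step (2) is Section~\ref{sec:cylinders}. Sections~\ref{sec:models} and~\ref{sec:variation} set up the equations at the cusp, and Sections~\ref{sec:smooth} and~\ref{sec:singular} solve them. The theorems above are deduced in Section~\ref{sec:proofs}. Step (5) is in the Appendix.

\section{Background and tools}\label{sec:background}

Throughout, $(X,\omega)$ is a non-arithmetic Veech surface of genus three. Its trace field $K$ is totally real, of degree two or three.

\subsection{The splitting of the Hodge bundle}

A finite cover $C$ of the Teichm\"uller curve carries a family of curves in which the zeros of $\omega$ are sections, and which extends to a stable family over the compactification $\overline C$. The fiber over a cusp is obtained by pinching the cylinders of a periodic direction. On this fiber $\omega$ has a simple pole at each node, and its zeros keep their orders~\cite{CM}. By the residue theorem no node is separating.

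\begin{Theorem}[M\"oller~\cite{Mo1,Mo2}]\label{theo:moller}\hfill
\begin{enumerate}
\item Over $C$, the cohomology $H^1(X,\R)$ is an orthogonal sum $V_1\oplus V_2\oplus V_3$ of variations of Hodge structure of rank two. The plane $V_1=\langle\re\omega,\operatorname{Im}\omega\rangle$ is defined over $K$, and $V_2=V_1^\sigma$ is a Galois conjugate. The plane $V_3$ is the other conjugate if $K$ is cubic, and is rational otherwise.
\item The difference of two zeros of $\omega$ is torsion in the factor of the Jacobian defined by the conjugates of $V_1$.
\end{enumerate}
\end{Theorem}

The Hodge bundle over $\overline C$ thus splits as $L_1\oplus L_2\oplus L_3$, with $L_1=\C\omega$. We divide all degrees by $\deg L_1$. Then $\lambda_j=\deg L_j$ are the Lyapunov exponents~\cite{BoM}.

\begin{Theorem}[Chen--M\"oller~\cite{CM}]\label{theo:CM}
One has $\lambda_2+\lambda_3=2/3$ in $\OM(2,2)^{\odd}$, and $\lambda_2+\lambda_3=5/6$ in $\OM(2,1,1)$.
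\end{Theorem}

\subsection{Values at the zeros}

Let $Z$ be a zero of $\omega$ of order $n-1$, and $T_Z$ the cotangent line bundle along $Z$. The leading term of $\omega$ gives $L_1\cong T_Z^{\otimes n}$, so $\deg T_Z=1/n$. Given a form $\beta$, we write $\beta(Z)$ for the value of $\beta/dz$ at $Z$, where $\omega=d(z^n)$.

\begin{Lemma}\label{lm:double}
In $\OM(2,2)^{\odd}$ and $\OM(2,1,1)$, for $j=2,3$ and every double zero $Z$, the evaluation map $L_j\to T_Z$ is zero or an isomorphism. In $\OM(2,1,1)$ it is zero for at least one $j$.
\end{Lemma}

\begin{proof}
In $\OM(2,2)^{\odd}$ only the multiples of $\omega$ vanish at both zeros. Hence $\lambda_j\le1/3$, and Theorem~\ref{theo:CM} gives $\lambda_2=\lambda_3=1/3$. In $\OM(2,1,1)$ only the multiples of $\omega$ vanish at all three zeros, so $\lambda_j\le1/2$. Hence both exponents are at least $1/3$, and one is larger. It remains to compare with $\deg T_Z=1/3$.
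\end{proof}

In the principal stratum, after an \'etale cover of $\overline C$, we identify the four bundles $T_{Z_i}$ with a single square root of $L_1$. Evaluation at the zeros is injective on each fiber of $L_2\oplus L_3$. Its image $\Lambda\subset\C^4$ is isotropic for the sum of squares, by the residue theorem for $\beta^2/\omega$. Recall that the isotropic planes of $\C^4$ form two rulings. Two distinct planes are complementary if they lie in the same ruling, and meet in a line otherwise.

\begin{Lemma}\label{lm:simple}
In $\OM(1,1,1,1)$ one has $\lambda_2=\lambda_3\le1/2$. For $j=2,3$ the image of $L_j$ lies in a constant isotropic plane $\Pi_j$, in the ruling opposite to that of $\Lambda$.
\end{Lemma}

\begin{proof}
The isotropic lines form the quadric $\PP^1\times\PP^1$. The bundle $L_j$ defines a map $(\zeta,\zeta_j):\overline C\to\PP^1\times\PP^1$, where $\zeta$ records $\Lambda$. The maps $\zeta_2,\zeta_3$ agree nowhere on the compact curve $\overline C$, so they are constant. Finally $\lambda_j=1/2-\deg\zeta$.
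\end{proof}

\subsection{Statements of the results}

Two distinct cylinders are {\it homologous} if their core curves are. The theorems of the introduction follow from the next two.

\begin{Theorem}\label{theo:exist}
A non-arithmetic Veech surface has two homologous cylinders in each of the following cases: it lies in $\OM(2,2)^{\odd}$ or $\OM(2,1,1)$; it lies in $\OM(1,1,1,1)$ and $\lambda_2<1/2$; it lies in $\OM(1,1,1,1)$ and is hyperelliptic.
\end{Theorem}

\begin{Theorem}\label{theo:prym}
A non-arithmetic Veech surface of genus three with two homologous cylinders is a Prym form.
\end{Theorem}

\section{Existence of homologous cylinders}\label{sec:cylinders}

\begin{proof}[Proof of Theorem~\ref{theo:exist}]
Assume that there are none. Then no fiber over $\overline C$ can be disconnected by two nodes. Write $\operatorname{div}\omega=D_0+D_1$, with $D_0,D_1$ effective of degree two and of disjoint supports. In the last case of the theorem, take two fibers of the hyperelliptic map.

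Some fiber carries a non-constant function $f$ with poles bounded by $D_1$. This is clear in the last case. In the others, the restriction of the relative dualizing sheaf to $D_0$ is a rank two bundle of degree $\frac13+\frac23$ or $\frac12+\frac12$, while $\lambda_2+\lambda_3<1$. The determinant of the restriction map from $L_2\oplus L_3$ therefore vanishes somewhere. There we take $f=\beta/\omega$ with $\beta$ in the kernel.

Consider any fiber with such a function. A maximal connected subcurve on which $f$ is constant would meet the other components in at least three points. This is impossible, since $f$ has degree at most two on those components. So $f$ is finite of degree two, and the two branches of each node form a fiber of $f$. The deck involution $J$ exchanges these branches. It negates $\omega$, because the trace of $\omega$ to $\PP^1$ has no poles. An involution negating $\omega$ fixes no simple zero, so $D_0$ is also a fiber of $f$.

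Since $J$ exchanges the two ends of every cylinder, it extends to the translation surfaces near the cusp, whatever the twists. Thus all smooth fibers are hyperelliptic with $D_1$ as a fiber, and the determinant vanishes identically. By the previous paragraph, every fiber over $\overline C$ has a function $f$ with divisor $D_0-D_1$.

The forms $f\omega$ and $\omega/f$ now span line subbundles of the Hodge bundle, whose tensor product is $L_1^{\otimes2}$. Each is nowhere zero along one of the sections $Z$, so each has degree at most $1/2$. This is a contradiction.
\end{proof}

\section{Models for the cusp}\label{sec:models}

From now on we assume that $(X,\omega)$ has two homologous cylinders, which we call the {\it middle} cylinders. In this section we describe the corresponding cusp and the conditions imposed by the limits of the periods.

\subsection{Periods near the cusp}

Make the middle cylinders vertical, of circumference $2\pi$, and let $X_0$ be the stable curve. Each vertical cylinder $e$, with core curve $\gamma_e$, gives a node with branches $e^+,e^-$, where $\omega$ has real residues $r_e,-r_e$. A {\it flat coordinate} at a branch is a local coordinate $w$ with $\omega=\pm r_e\,dw/w$. The nearby fibers $X_t$ are obtained by gluing flat coordinates:
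$$
ww'=h_e,\qquad h_e=c_et^{m_e},\quad c_e\ne0,
$$
where the positive integers $m_e$ are proportional to the moduli. We say that a path between zeros {\it traverses $e$} if it crosses $\gamma_e$ once, from the side of $e^+$, and crosses no other core curve. We scale $t$ so that $\re\int\omega=m_er_e\log|t|$ along such paths.

The logarithm of the monodromy, $Mv=\sum m_ev(\gamma_e)\langle\,\cdot\,,\gamma_e\rangle$, preserves each $V_j$ and is nilpotent on it. Up to sign, $\langle v,Mv'\rangle=\sum m_ev(\gamma_e)v'(\gamma_e)$. So the restriction of $V_j$ to the core curves has rank at most one. If the rank is one, $L_j$ has a generator $\beta_t$ near $t=0$ whose periods on the $\gamma_e$ are $2\pi is_e$, with $s_e$ real and constant. Moreover the vectors $(s_e)$ attached to distinct $j$ are orthogonal:
\begin{equation}\label{eq:orth}
\sum_e m_es_es'_e=0.
\end{equation}
For $j=1$ the vector is $(r_e)$, and $r_e\in K$. For $j=2$ we take $(r_e^\sigma)$ and call the generator $\alpha_t$. If $K$ is cubic, all that we prove about $\alpha$ holds for both choices of $\sigma$.

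\begin{Lemma}\label{lm:periods}
There is a multivalued function $\tau(t)$ such that, for every path $\gamma$ between zeros,
$$
\int_\gamma\alpha_t=\tau(t)\sum_e\langle\gamma,\gamma_e\rangle m_er_e^\sigma+2\pi i\kappa^\sigma,
$$
with $\kappa\in K$ independent of $t$. If $\gamma$ crosses no core curve, then $\int_\gamma\omega=2\pi i\kappa$.
\end{Lemma}

\begin{proof}
Choose $v\in V_1$ defined over $K$ with $v(\gamma_e)=r_e$. Then $[\omega]=2\pi iv+(\log t+\mathrm{const})Mv$ and $[\alpha_t]=2\pi iv^\sigma+\tau(t)Mv^\sigma$. By Theorem~\ref{theo:moller}(2) there is a rational cycle $\gamma'$ on which $\omega$ and $\alpha_t$ have the same integrals as on $\gamma$, for all $t$. The coefficient of $\log t$ in $\int_\gamma\omega$ gives $Mv(\gamma')=\sum\langle\gamma,\gamma_e\rangle m_er_e$. Apply $\sigma$, and put $\kappa=v(\gamma')$.
\end{proof}

Let $\gamma$ traverse $e$. The form $\alpha_0-(r^\sigma_e/r_e)\omega$ has no pole at $e$. Letting $t\to0$ we obtain a real number $\delta$, independent of $e$, such that
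\begin{equation}\label{eq:zero}
\re\int_\gamma\Big(\alpha_0-\frac{r_e^\sigma}{r_e}\,\omega\Big)=-\delta\,m_er_e^\sigma .
\end{equation}

\subsection{The two sides}

The middle nodes cut $X_0$ into two {\it sides} $Y_0,Y_1$. Each has arithmetic genus one, has two {\it ends} with residues $\pm1$, and carries a double zero or two simple zeros of $\omega$. The other nodes are called {\it internal}. A hyperelliptic involution acts by $-1$ on homology, so it preserves each side. Hence the stratum is $\OM(2,2)^{\odd}$, $\OM(2,1,1)$ or $\OM(1,1,1,1)$.

We drop the index $i$ when we discuss one side $Y=Y_i$. Write a generator of its dualizing sheaf as $f\omega$. The function $f$ has degree two and vanishes at the ends. Therefore
$$
Y:\ y^2=P(f)=1+af+bf^2+cf^3+df^4,\qquad \omega=\frac{\mathrm df}{fy}.
$$
The end $(0,\pm1)$ has residue $\pm1$. The zeros of $\omega$ lie over $f=\infty$, and $d=0$ exactly when the zero is double. The involution $J(f,y)=(f,-y)$ negates $\omega$ and exchanges the branches of each internal node. As $X_0$ is stable and has no separating node, $Y$ follows one of three models, after rescaling $f$.

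\begin{itemize}
\item {\bf Model S.} The side is smooth.
\item {\bf Model N.} The side is rational with one node: $P=(1-f)^2(1+kf+df^2)$. We put $v=y/(1-f)$. The branches of the node are $f=1$, $v=\mp u$, with residues $\pm r$, where $u=1/r>0$ and $u^2=1+k+d$. Note that $a=k-2$.
\item {\bf Model B.} The side consists of two rational curves meeting at two nodes: $P=(1-pf)^2(1+qf)^2$ with $p+q=1$. On the component of the end $(0,1)$, the residues at $f=1/p$ and $f=-1/q$ are $-p$ and $-q$. We write $m_p,m_q$ for the two moduli, and we put $k=2pq$.
\end{itemize}

At all four ends we use the flat coordinate $w=f+O(f^2)$. Integrating $\omega$ gives
\begin{equation}\label{eq:flat}
\frac1f=\frac1w-\frac a2+b^*w+c^*w^2+\cdots,\qquad b^*=\frac{a^2-4b}{16},\qquad c^*=-\frac c6\ \text{ if }a=0 .
\end{equation}
The end $(0,\pm1)$ of $Y_0$ is glued to the end $(0,\mp1)$ of $Y_1$ with a parameter $h_\pm=c_\pm t^{m_\pm}$.

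Extend the function $f_i$ of $Y_i$ by zero on the other side. Every stable form is then $(s+x_0f_0+x_1f_1)\omega$ for some constants. For $\alpha_0$ we have $s=1$. Unless another form is specified, $x_0,x_1$ are the coefficients of $\alpha_0$.

\subsection{Equations of order zero}

Put $\ell=\log\frac{1+\sqrt5}2$.

\begin{Proposition}\label{prop:zero}
One has $\delta\ne0$ and $m_+=m_-=:m$. The coefficient $x_i$ is non-zero if and only if $Y_i$ is singular. Moreover:
\begin{enumerate}
\item In Model N, $r^\sigma=r(1+x)$ and
\begin{equation}\label{eq:N0}
\delta\,m_e\,rr^\sigma=2x\E,\qquad \E:=rL,
\end{equation}
with $L>0$ as follows. For a double zero, $k=u^2-1$ and $L=\log\left|\frac{u+1}{u-1}\right|$. For simple zeros there are $\varphi\ne\psi$ in $\pi\Q\cap(0,\pi)$ such that
$$
r=\frac{\sin\varphi}{\sin\psi},\quad
k=\frac{2\cos\varphi(\cos\varphi-\cos\psi)}{\sin^2\varphi},\quad
d=-\frac{(\cos\varphi-\cos\psi)^2}{\sin^2\varphi},\quad
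e^L=\left|\frac{\sin\frac{\varphi+\psi}2}{\sin\frac{\varphi-\psi}2}\right|.
$$
\item In Model B, $K=\Q(\sqrt5)$ and $a/x>0$. Put $n=2\sqrt5\,\ell/\delta$. Up to exchanging $p$ and $q$, either
$$
\text{\rm(B1)}\quad p^2+p=1,\ (m_p,m_q)=(2n,n),\qquad\text{or}\qquad
\text{\rm(B2)}\quad pq=-1,\ m_p=m_q=n.
$$
The sum $m_ppp^\sigma+m_qqq^\sigma$ equals $-n$ in {\rm(B1)} and $-2n$ in {\rm(B2)}.
\end{enumerate}
\end{Proposition}

\begin{proof}
On a smooth side $\omega$ and $\alpha_0$ have purely imaginary periods, so $x=0$. Since $\alpha_0\ne\omega$, some singular side has $x\neq0$. Consider such a side.

In Model N put $\vartheta=(1-f)\omega=\mathrm df/(fv)$. It has poles only at the ends, and the integrand of~\eqref{eq:zero} is $-x\vartheta$. So~\eqref{eq:N0} holds with $2L=\re\int_{e^-}^{e^+}\vartheta$. For a double zero, $\vartheta=\mathrm d\log\frac{v-1}{v+1}$, which gives $L$.

For simple zeros, let $2\pi iI$ and $2\pi iI'$ be the integrals of $\vartheta$ and $uf\omega$ between them. By Lemma~\ref{lm:periods}, $I+r^\sigma I'=\kappa^\sigma$ for every embedding $\sigma$ of $K$, including the identity. As $r$ generates $K$, both $I$ and $I'$ are rational. Take a coordinate $\xi$ with the zeros at $0,\infty$ and $J(\xi)=1/\xi$. The ends and the branches of the node are then roots of unity $e^{\pm i\varphi}$ and $e^{\pm i\psi}$. At $\xi=e^{i\theta}$ we have
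$$
f=\frac{\cos\varphi-\cos\theta}{\cos\varphi-\cos\psi},\qquad v=\frac{\sin\theta}{\sin\varphi},\qquad \vartheta=\mathrm d\log\frac{\xi-e^{i\varphi}}{\xi-e^{-i\varphi}},
$$
and the formulas follow.

In Model B we have $p^\sigma=p+x$ and $q^\sigma=q-x$. Integrating from zero to zero, \eqref{eq:zero} reads
\begin{equation}\label{eq:B0}
\delta\,m_p\,pp^\sigma=-2x\log|q|,\qquad \delta\,m_q\,qq^\sigma=2x\log|p|.
\end{equation}
The two logarithms cannot both vanish. So $\delta\ne0$ in both models, and~\eqref{eq:zero} then forces $x\ne0$ on every singular side. Next, apply~\eqref{eq:zero} to a path traversing one middle cylinder and to its image under $J$. As $J$ negates $\alpha_0-\omega$, we get $m_+=m_-$.

It remains to solve~\eqref{eq:B0}. If $K$ were cubic, $(p/q)^\sigma$ would be the same for both choices of $\sigma$. Then $p$ would be rational and $x=0$. So $K$ is quadratic, and $|p|^i=|q|^j$ for some non-zero integers $i,j$. Suppose that a finite valuation is non-zero on $p$. It is then non-zero on $q$, and $p+q=1$ makes the two values equal. Hence $i=j$ and $p=1/2$, which is excluded. Thus $p$ and $1-p$ are real quadratic units. Their norms are $\pm1$, which leaves only (B1) and (B2). The moduli follow from~\eqref{eq:B0}. Finally $a=2(q-p)$, so $a/x$ equals $2(2p-1)/(2p+1)>0$ in (B1), and $2$ in (B2).
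\end{proof}

In Model B we define $\E=-(p\log|p|+q\log|q|)/pq$. It is positive, and
\begin{equation}\label{eq:kEB}
k\E=2\sqrt5\,\ell\,p\qquad\text{in case (B1).}
\end{equation}

\begin{Lemma}\label{lm:energy}
Suppose that both sides are singular. Then $L_3$ has a generator $\eta_t$ with real constant residues, and the coefficients $x_0',x_1'$ of $\eta_0$ are non-zero and satisfy
\begin{equation}\label{eq:energy}
\E_0x_0x_0'+\E_1x_1x_1'=0.
\end{equation}
The stratum is not $\OM(2,1,1)$.
\end{Lemma}

\begin{proof}
The core curves span a space of dimension three, so $V_3$ does not vanish on them. By~\eqref{eq:N0} and~\eqref{eq:B0}, $\delta\sum_e m_er_e^\sigma\Res_{e^+}(f_i\omega)=2x_i\E_i$. Now~\eqref{eq:orth}, applied to $(\alpha,\omega)$ and to $(\alpha,\eta)$, gives~\eqref{eq:energy}. Since $(x_0',x_1')\ne0$, both entries are non-zero. So neither $\alpha_0$ nor $\eta_0$ vanishes at a zero of $\omega$, and Lemma~\ref{lm:double} excludes $\OM(2,1,1)$.
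\end{proof}

\section{Variation of the eigenforms}\label{sec:variation}

Let $\beta_t$ be $\alpha_t$, or $\eta_t$ if both sides are singular. In this section $x_0,x_1$ are the coefficients of $\beta_0$. We compute the first terms of $\beta_t-\beta_0$.

\subsection{Principal parts}

Remove fixed small discs around the ends and the branches from the normalization of $Y_i$. What remains embeds in every $X_t$, and there $\beta_t-\beta_0=\mathrm dg_i$ is exact. (On a smooth side this uses Lemma~\ref{lm:periods}.) Write $g_i=g_i^{\ev}+g_i^{\odd}$ with respect to $J$. We normalize $g_i^{\ev}$ to vanish at the zeros of $\omega$, and in Model B we do the same for $g_i^{\odd}$. For $\beta=\alpha$, Lemma~\ref{lm:periods} shows that both parts vanish at all zeros, in every model.

The function $g_i$ is determined by its principal parts on the boundary circles, and it depends continuously and linearly on them. These principal parts come from the opposite branches. Indeed, on the annulus $ww'=h_e$ a primitive of $\beta_t-(s_e/r_e)\omega$ has the form $\mathrm{const}+\sum_{n\ge1}(\pi_nw^n+\pi_n'w'^n)$. The coefficients are holomorphic in $t$, with uniform geometric bounds. So the principal part in $w$ is $\sum\pi_n'h_e^nw^{-n}$.

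For the middle cylinders, let $\pi_n^{\ev}\pm\pi_n^{\odd}$ be the coefficients at the ends $(0,\pm1)$ of $Y_1$. The principal part of $g_0$ at its end $(0,\pm1)$ is
\begin{equation}\label{eq:transmit}
\sum_{n\ge1}(\pi_n^{\ev}\mp\pi_n^{\odd})\,h_\pm^n\,w^{-n}.
\end{equation}
The same formula gives the principal parts of $g_1$ from the coefficients on $Y_0$, with $h_+$ and $h_-$ exchanged. On each side $\pi_n^{\ev}$ is the $n$-th Laurent coefficient of $g^{\ev}$, and at $t=0$
\begin{equation}\label{eq:source}
\sum\pi_n^{\odd}w^n=x\int f\,\frac{\mathrm dw}w=x\Big(w+\frac a4w^2+\cdots\Big).
\end{equation}

Denote by $[g]$ the constant term of a Laurent series in a flat coordinate. The integral of $\alpha_t-(r_e^\sigma/r_e)\omega$ along a path traversing $e$ differs from its limit by $[g]_{e^+}-[g]_{e^-}$. By Lemma~\ref{lm:periods} there is thus a function $\Delta(t)$ such that, for $\beta=\alpha$ and all $e$,
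\begin{equation}\label{eq:edge}
[g]_{e^+}-[g]_{e^-}=m_er_e^\sigma\,\Delta(t).
\end{equation}
Subtracting the equations of the two middle cylinders, we find that at the ends
\begin{equation}\label{eq:even}
[g_0^{\ev}]=[g_1^{\ev}]\qquad\text{for }\beta=\alpha .
\end{equation}

\subsection{The even part}

Since $J$ exchanges the branches of an internal node, the principal part of $g^{\ev}$ there is $O(t)$ times the size of $g^{\ev}$. So the leading term of $g^{\ev}$ is determined by the ends alone, whatever the internal moduli. Put $h=(h_+-h_-)/2$. From~\eqref{eq:transmit} and~\eqref{eq:source},
\begin{equation}\label{eq:geven}
g_0^{\ev}=-\frac{x_1h}{f_0}+o(t^m),\qquad g_1^{\ev}=\frac{x_0h}{f_1}+o(t^m).
\end{equation}
With~\eqref{eq:flat} and~\eqref{eq:even} this proves the following.

\begin{Lemma}\label{lm:twist}
If $c_+\ne c_-$, then the coefficients of $\alpha_0$ satisfy $x_1a_0+x_0a_1=0$.
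\end{Lemma}

\subsection{The odd part}

Assume in this subsection that both sides are singular. We call the cusp {\it exceptional} if $c_++c_-=0$ and all internal moduli are at least $2m$. Otherwise we call it {\it regular}.

For a regular cusp, let $\mu$ be the least of the internal moduli and, if $c_++c_-\ne0$, of $m$. Put $T=-(c_++c_-)/2$ if $m=\mu$, and $T=0$ otherwise. When $c_++c_-=0$, the odd principal parts at the ends are $O(t^{2m})$, by~\eqref{eq:transmit} and~\eqref{eq:geven}. In all cases
$$
g_i^{\odd}=t^\mu G_i+o(t^\mu),
$$
where $G_i$ is a rational function with simple poles. Its principal part at the end $(0,1)$ is $A_i/w$, with $A_0=Tx_1$ and $A_1=Tx_0$. Explicitly,
$$
G=A\frac vf+B\frac v{1-f}\quad\text{(Model N)},\qquad
G=\frac Af+\frac{B_p}{f-1/p}+\frac{B_q}{f+1/q}\quad\text{(Model B)},
$$
the second formula holding on the component of $(0,1)$. Each of $B,B_p,B_q$ is $x$ times a constant independent of $\beta$. This constant is non-zero exactly when the node has modulus $\mu$.

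For $\beta=\alpha$, equation~\eqref{eq:edge} gives a constant $\delta'$ such that $G\omega$ has residue $-\delta'm_er_er_e^\sigma$ at the branches of every internal node. Computing the residues, and using~\eqref{eq:N0}, we get
\begin{gather}
A+B=\delta'm_err^\sigma=2x\E\,\delta'/\delta\qquad\text{(Model N)},\label{eq:N1}\\
\left\{\begin{aligned}
p^2\big(A-(1+q)B_p+qB_q\big)&=\delta'm_ppp^\sigma\\
q^2\big({-A}-pB_p+(1+p)B_q\big)&=\delta'm_qqq^\sigma
\end{aligned}\right.\qquad\text{(Model B)}.\label{eq:B1}
\end{gather}

Let $\varepsilon_i$ be the value of $\mathrm dG_i/\beta_0$ at a zero of $\omega$ on $Y_i$. Expanding at $f=\infty$ gives
\begin{equation}\label{eq:eps}
x\varepsilon=\frac k2A-\Big(\frac k2+d\Big)B\quad\text{(Model N)},\qquad
x\varepsilon=\frac k2(A+B_p+B_q)\quad\text{(Model B)}.
\end{equation}

\begin{Proposition}\label{prop:key}
At a regular cusp, $\varepsilon_0=\varepsilon_1$ both for $\alpha$ and for $\eta$. If $T\ne0$, then
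\begin{equation}\label{eq:key}
k_0\E_0=k_1\E_1 .
\end{equation}
\end{Proposition}

\begin{proof}
In $\OM(2,2)^{\odd}$, Lemma~\ref{lm:double} shows that the cube of $\beta(Z_0)/\beta(Z_1)$ is a holomorphic function on $\overline C$, hence a constant. The form $\mathrm dg^{\ev}$ vanishes at these fixed points of $J$. So $\varepsilon_0=\varepsilon_1$.

In the principal stratum, $J$ acts on the space $\C^4$ of values at the zeros, and it reverses the sign of the quadratic form. Its eigenspaces are therefore complementary isotropic planes. The anti-invariant one is the plane $\Lambda$ of the cusp. The plane $\Pi_j$ of Lemma~\ref{lm:simple} meets each eigenspace in a line, and is the sum of these lines. Hence the values of $\beta_0+\mathrm dg^{\odd}$ at the zeros stay proportional to those of $\beta_0$. Again $\varepsilon_0=\varepsilon_1$.

By~\eqref{eq:eps}, this equality says that $k_0Tz-k_1T/z$ has the same value at $z=x_1/x_0$ for $\alpha$ and at the corresponding ratio $z'$ for $\eta$. By~\eqref{eq:energy}, $zz'=-\E_0/\E_1<0$, so $z\ne z'$. If $T\ne0$ we obtain $k_0zz'=-k_1$, which is~\eqref{eq:key}.
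\end{proof}

\section{Case of a smooth side}\label{sec:smooth}

\begin{Proposition}\label{prop:smooth}
If $Y_1$ is smooth, then $(X,\omega)$ is a Prym form.
\end{Proposition}

\begin{proof}
We work with $\beta=\alpha$. Here $x_1=0$, $x_0\ne0$, and $Y_0$ is singular. \smallskip

{\bf Step 1: $h_\pm=\pm h$ and $a_1=0$.} The residue theorem for $g_1f_1\omega$ on $Y_1$ gives, at order $t^m$, $x_0(c_++c_-)=0$. So $h_\pm=\pm h$, and Lemma~\ref{lm:twist} gives $a_1=0$. Formula~\eqref{eq:transmit} now reverses parity for odd $n$ and preserves it for even $n$. \smallskip

{\bf Step 2: $a_0=0$.} Since $\alpha_t-\omega=\mathrm dg_1=O(h)$ on $Y_1$, we have $g_0^{\ev}=O(h^2)$. So only the term $n=2$ contributes to $g_1^{\odd}$ at order $h^2$. As $a_1=0$, the function $y/f^2$ on $Y_1$ has principal parts $\pm w^{-2}$. Thus
$$
g_1^{\odd}=-\frac{x_0a_0}4\,h^2\,\frac y{f^2}+o(h^2).
$$
Suppose $a_0\ne0$. If the zeros on $Y_1$ are simple, $y/f^2$ does not vanish there, whereas $g_1^{\odd}$ does. If $Y_1$ has a double zero $Z$, then $y/f^2$ has a simple zero at $Z$. So $\alpha_t(Z)\ne0$ for small $t\ne0$, while $\alpha_0(Z)=0$, contrary to Lemma~\ref{lm:double}. Hence $a_0=0$.

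By Proposition~\ref{prop:zero}, $Y_0$ is in Model N, with $k_0=2$ and $d_0\le0$. Therefore $b_0=d_0-3$ and $b_0^*>0$. \smallskip

{\bf Step 3: $c_1=0$.} On $Y_0$ the series~\eqref{eq:source} is now $x_0(w-b_0^*w^3/3+\cdots)$. The term $n=2$ contributes $O(h^4)$ to $g_1^{\ev}$. Hence, for some function $\nu(t)$,
$$
g_1^{\ev}=\frac{\nu(t)}{f_1}-\frac{x_0b_0^*h^3}{3f_1^3}+o(h^3),\qquad [g_1^{\ev}]=-x_0b_0^*c_1^*h^3+o(h^3).
$$
Here we used $[1/f_1]=0$ and $[1/f_1^3]=3c_1^*$. In the other direction, $g_1^{\odd}=o(h^2)$, and~\eqref{eq:geven} gives $\pi_2^{\ev}=x_0c_1^*h+o(h)$ on $Y_1$. Hence
$$
g_0^{\ev}=\frac{x_0c_1^*h^3}{f_0^2}+o(h^3),\qquad [g_0^{\ev}]=2x_0b_0^*c_1^*h^3+o(h^3).
$$
By~\eqref{eq:even}, $c_1^*=0$. So the polynomial $P_1$ is even. \smallskip

The map $(f,y)\mapsto(-f,-y)$ is then an involution of $Y_1$ without fixed points. It negates $\omega$, exchanges the ends, and sends $w$ to $-w$. Since $h_-=-h_+$, it glues with the involution $J$ of $Y_0$ to an involution of $X_t$. This involution negates $\omega$ and has four fixed points, so its quotient has genus one.
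\end{proof}

\section{Case of two singular sides}\label{sec:singular}

In this section both sides are singular. We say that they are {\it isomorphic} if $P_0=P_1$ after rescaling $f$. We first show that this is enough to give a Prym involution, and then prove it at regular cusps.

\begin{Proposition}\label{prop:iso}
If the sides are isomorphic, then $(X,\omega)$ is a Prym form.
\end{Proposition}

\begin{proof}
Identify the two sides. Corresponding nodes have the same residues, so $x_0=x_1$. They have the same moduli, by Proposition~\ref{prop:zero}. Let $\rho$ exchange the sides by $(f,y)\mapsto(f,-y)$. It negates $\omega$, and it exchanges the two branches of each middle node. Let $z_0,z_1$ be the vectors of gluing parameters of the internal nodes, in corresponding flat coordinates. If $z_0=z_1$, then $\rho$ extends to the glued surface. It has two fixed points in each middle cylinder and no others, so it is a Prym involution.

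To prove that $z_0=z_1$ on $X_t$, let $h_+,h_-,z_0,z_1$ vary independently. As all components of $X_0$ are rational, the periods $2\pi ir_e^\sigma$ still define a form $\alpha$, and hence functions $g_i$, holomorphic in these parameters. Consider the vector
$$
F=\big([g_0^{\odd}]_{e^+}-[g_1^{\odd}]_{e^+}\big)_e,
$$
indexed by the internal nodes of a side. It vanishes on $X_t$ by~\eqref{eq:edge}. It also vanishes when $z_0=z_1$, since then $\rho^*\alpha=-\alpha$. Up to non-zero diagonal factors, $\partial F/\partial z_0$ at the origin is given by the left side of~\eqref{eq:N1} or~\eqref{eq:B1} with $A=0$. This is invertible; in Model B note that $(1+p)(1+q)-pq=2$. By the implicit function theorem, $F=0$ is equivalent to $z_0=z_1$ near the origin.
\end{proof}

\begin{Proposition}\label{prop:regular}
At a regular cusp the sides are isomorphic.
\end{Proposition}

By Lemma~\ref{lm:energy} there are two strata to consider.

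\subsection{Two double zeros}

Both sides are in Model N, with $d=0$. Equation~\eqref{eq:key} holds even if $T=0$. Indeed, in that case put $U_i=B_i/x_i$. These are not both zero. Equation~\eqref{eq:N1} gives $U_0/\E_0=U_1/\E_1$, and $\varepsilon_0=\varepsilon_1$ gives $k_0U_0=k_1U_1$.

Now $k\E=\Phi(u)$, where $\Phi(u)=(u-u^{-1})\log\left|\frac{u+1}{u-1}\right|$. For $u>1$,
$$
\Phi(u)=2-\sum_{j\ge1}\frac{4u^{-2j}}{4j^2-1}
$$
is positive and increasing. Moreover $\Phi(1/u)=-\Phi(u)$. So $\Phi$ is injective, and $u_0=u_1$. \qed

\subsection{Four simple zeros}

Here $\beta=\alpha$, and $\varepsilon$ is the common value of $\varepsilon_0,\varepsilon_1$. In Model N the function $G$ vanishes at both zeros, which means $A=B$.

Suppose that some side is in Model N. We claim that $T\ne0$. Otherwise $A=B=0$ on that side, so $\delta'=0$ by~\eqref{eq:N1}. Then $G=0$ on the other side too, by~\eqref{eq:N1} or~\eqref{eq:B1}. No node would have modulus $\mu$, against the definition of $\mu$. So $T\ne0$ and $\delta'\ne0$, and~\eqref{eq:key} holds. On each side in Model N the node has modulus $\mu=m$, and~\eqref{eq:N1} and~\eqref{eq:eps} give
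\begin{equation}\label{eq:dE}
-d\,\E=\delta\varepsilon/\delta' .
\end{equation}

\noindent{\bf First case: Models N and N.} By~\eqref{eq:key} and~\eqref{eq:dE}, the sides have the same $d\E$ and the same ratio $k/d=-2\cos\varphi/(\cos\varphi-\cos\psi)$. So the vectors $(\cos\varphi_i,\cos\psi_i)$ are proportional. Changing the sign of such a vector does not change $P$, so we may assume that the factor is positive. Now
$$
-d\,\E=|\cos\varphi-\cos\psi|\,\frac L{\sinh L},\qquad \sinh L=\frac{\sin\varphi\sin\psi}{|\cos\varphi-\cos\psi|}.
$$
When the vector is dilated, $L$ decreases and $-d\E$ increases strictly. Hence the two vectors are equal. \medskip

\noindent{\bf Second case: Models N and B.} We show that this does not occur. We have $n\ge\mu=m$. If $n>m$, then $B_p=B_q=0$, and~\eqref{eq:B1} makes $p^2/q^2$ rational, which is false. So $n=m$. By~\eqref{eq:orth}, $2+rr^\sigma$ equals $1$ in (B1) and $2$ in (B2). We are therefore in (B1), with $rr^\sigma=-1$ and $B_p=0$. Using $q=p^2=1-p$, we solve~\eqref{eq:B1} and apply~\eqref{eq:eps}:
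$$
A=-n\delta'\,\frac{8+5p}2,\qquad B_q=n\delta'\,\frac{1+p}2,\qquad \varepsilon=\frac{n\delta'}2 .
$$
On the side in Model N we have $x=-(1+u^2)$. Equations~\eqref{eq:N0}, \eqref{eq:dE}, \eqref{eq:key} and~\eqref{eq:kEB} give on that side
$$
(1+u^2)\E=\sqrt5\,\ell,\qquad -d\E=\sqrt5\,\ell,\qquad k\E=2\sqrt5\,\ell\,p .
$$
So $d=-(1+u^2)$ and $k=2p(1+u^2)$. Then $u^2=1+k+d$ yields $u^2=p/q=1/p$. But $1/p$ has norm $-1$, so it is not a square in $K$. \medskip

\noindent{\bf Third case: Models B and B.} Since $a/x>0$ on both sides, Lemma~\ref{lm:twist} gives $c_+=c_-$. The number $n$ is the same for both sides. Two sides in (B2) are isomorphic. If both are in (B1), then $m=n$ by~\eqref{eq:orth}. So $T\neq0$, and~\eqref{eq:key} and~\eqref{eq:kEB} give $p_0=p_1$. If there is one side of each kind, then $m=3n/2$ and $\mu=n$. On the side in (B1) we get $A=B_p=0$ and $B_q\ne0$. The quotient of the two equations~\eqref{eq:B1} is then $p=-2$, which is absurd.

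This proves Proposition~\ref{prop:regular}. \qed

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{theo:prym}]
If a side is smooth, apply Proposition~\ref{prop:smooth}. Otherwise the sides are isomorphic, by Proposition~\ref{prop:regular} at a regular cusp and by Proposition~\ref{prop:exceptional} at an exceptional one. Proposition~\ref{prop:iso} concludes.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{theo:main} and~\ref{theo:principal}]
Theorems~\ref{theo:exist} and~\ref{theo:prym}, with Lemma~\ref{lm:simple}, give Theorem~\ref{theo:principal} and the first assertion of Theorem~\ref{theo:main}. The Prym loci of $\OM(2,1,1)$ and $\OM(2,2)^{\odd}$ contain no primitive Teichm\"uller curve, by~\cite[Theorem 1.2]{LM} and~\cite[Theorem 1.1]{BF}. A non-arithmetic Veech surface in one of these strata therefore covers a Veech surface of genus two. By the Riemann--Hurwitz formula the cover is unramified of degree two. This is impossible in $\OM(2,1,1)$, and in $\OM(2,2)$ the base lies in $\OM(2)$.
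\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:genus2}]
Let $(Y,q)$ generate a non-arithmetic Teichm\"uller curve. By~\cite{Vas} its zeros are simple. So $Y$ is $y^2=S(x)$ and $q=x\,dx^2/S(x)$, where $S$ is a sextic with simple non-zero roots. As in~\cite{Vas}, consider
$$
X:\ y^2=xS(x),\qquad \omega=x\,dx/y .
$$
The surfaces $(Y,q)$ and $(X,\omega^2)$ cover the same flat sphere, and are branched only over its singular points. Their Veech groups are thus commensurable~\cite{GJ}. The zeros of $\omega$ are two Weierstrass points, so $(X,\omega)\in\OM(2,2)^{\odd}$.

By Theorems~\ref{theo:exist} and~\ref{theo:prym}, $X$ has a Prym involution. It descends to a non-trivial involution of the sphere preserving $x\,dx^2/S(x)$, hence preserving $\{0,\infty\}$. This cannot be $x\mapsto-x$, for $S$ would be even and the differential would change sign. After rescaling $x$ it is $x\mapsto1/x$. Then $S(x)=x^3p(s)$ with $s=x+x^{-1}$, and
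$$
\frac{x\,dx^2}{S(x)}=\frac{ds^2}{(s^2-4)p(s)} .
$$
The map $x\mapsto s$ is branched only over poles of the right side. So $(Y,q)$ and the surface $ds/\sqrt{(s^2-4)p(s)}$ in $\OM(2)$ have commensurable Veech groups. This proves both implications.
\end{proof}

\appendix

\section{Exceptional cusps}

\begin{Proposition}\label{prop:exceptional}
At an exceptional cusp the sides are isomorphic.
\end{Proposition}

Put $I=a/x$ on each side. Since $c_-=-c_+$, Lemma~\ref{lm:twist} gives
\begin{equation}\label{eq:I}
I_0+I_1=0 .
\end{equation}

\subsection{The trace field is quadratic}

Suppose that $K$ is cubic. Both sides are in Model N. Lemma~\ref{lm:twist} applies to both conjugate forms, and their ratios $x_1/x_0$ differ by~\eqref{eq:energy}. So $a=0$, that is $k=2$. For a double zero this gives $u^2=3$.

For simple zeros it gives $\cos\varphi\cos\psi=\cos2\varphi$ and $u^2=4-1/\cos^2\varphi$. All conjugates of $u^2$ are positive, so all conjugates of $e^{2i\varphi}$ have real part greater than $-1/2$. The order of this root of unity is then $4$, $6$ or $10$, and $u^2\in\Q(\sqrt5)$.

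In both cases $u$ cannot generate a cubic field. So $K$ is quadratic. We write $\Nm$ for its norm.

\subsection{Norms}

In Model N the number $E=e^L>1$ is algebraic. Extend $\sigma$ to $\overline\Q$. Then $\log|E^\sigma|$ has the sign of $r^\sigma$. This is clear for a double zero. For simple zeros, $\sigma$ multiplies $\varphi$ and $\psi$ by a common integer, and we use $\sin^2\frac{\varphi+\psi}2-\sin^2\frac{\varphi-\psi}2=\sin\varphi\sin\psi$. Equation~\eqref{eq:N0} reads $\delta m_e\Nm(r)=2(r^\sigma-r)L$.

By~\eqref{eq:I} the sides are not both in Model B. If one is, then on the other side $L$ is a rational multiple of $\ell$, so $\Nm(r)<0$. Equation~\eqref{eq:orth} then gives $2m>n$, although $n\ge2m$.

So both sides are in Model N, and $L_0/L_1\in\Q$. Thus $E_0^i=E_1^j$ for coprime positive integers $i,j$, and $\Nm(r_0),\Nm(r_1)$ have the same sign. Let $m_0,m_1\ge2m$ be the internal moduli. By~\eqref{eq:orth}, $2m+m_0\Nm(r_0)+m_1\Nm(r_1)=0$. Hence
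\begin{equation}\label{eq:norms}
\Nm(r_0)<0,\qquad \Nm(r_1)<0,\qquad |\Nm(r_0)|+|\Nm(r_1)|\le1,
\end{equation}
and equality forces $m_0=m_1=2m$.

\subsection{Two double zeros}

Put $u'=-u^\sigma>0$, so that $uu'>1$. Then $I=-(u^2-3)u'/(u+u')$, and
$$
I+I^\sigma=3-uu',\qquad I-I^\sigma=-\frac{(u-u')(uu'+3)}{u+u'} .
$$
By~\eqref{eq:I}, $u_0u_0'+u_1u_1'=6$, and the differences $u_0-u_0'$, $u_1-u_1'$ have opposite signs or both vanish.

On the other hand, regard $L$ as a function of $u$. Conjugating $E_0^i=E_1^j$ shows that $L(u')/L(u)$ is the same on both sides. Now $L$ is a decreasing function of $u+u^{-1}$, and $uu'>1$. So $L(u')/L(u)-1$ has the sign of $u-u'$. Both differences therefore vanish.

Thus $u_0,u_1>1$, $u_0^2+u_1^2=6$, and $E_0,E_1$ have norm one. Write $E_0=\theta^j$ and $E_1=\theta^i$, with $\theta\in K$ of norm one. The numbers $S=E+E^{-1}-2=4/(u^2-1)$ satisfy $S_0S_1=S_0+S_1$. This is a monic integral equation for the rational number $\theta+\theta^{-1}$, which is therefore an integer. So $S_0,S_1$ are positive integers, and both equal $2$. Hence $u_0=u_1$.

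\subsection{Four simple zeros}

McMullen~\cite{Mc3} proved that exactly $15$ pairs $0<\varphi<\psi\le\pi/2$ in $\pi\Q$ have a quadratic ratio of sines. Six of them give units; as multiples of $\pi$ they are $(\frac1{10},\frac16)$, $(\frac1{10},\frac3{10})$, $(\frac16,\frac3{10})$, $(\frac15,\frac25)$, $(\frac18,\frac38)$ and $(\frac1{12},\frac5{12})$. These are excluded by~\eqref{eq:norms}. Replacing both angles by their supplements does not change the side, so we may assume $\varphi\le\pi/2$. The other nine pairs, ordered so that $|\Nm(r)|<1$, give the sides in Table~\ref{tab:sines}.

\begin{table}[htbp]
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{|c|c|c|c|c|}
\hline
K&\varphi/\pi&\psi/\pi&\Nm(r)&I\\ \hline
\Q(\sqrt2)&1/4&1/2&-1/2&0\\
&1/6&1/4,\ 3/4&-1/2&-2+\sqrt6,\ \ -2-\sqrt6\\ \hline
\Q(\sqrt3)&1/3&1/2&-3/4&2/3\\
&1/6&1/3,\ 2/3&-1/3&-2+\sqrt3,\ \ -2-\sqrt3\\
&1/12&1/4,\ 3/4&-1/2&-2/\sqrt3,\ \ -4-10/\sqrt3\\
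&5/12&1/4,\ 3/4&-1/2&-4+10/\sqrt3,\ \ 2/\sqrt3\\ \hline
\Q(\sqrt5)&1/10&1/2&-1/4&-2-6/\sqrt5\\
&3/10&1/2&-1/4&-2+6/\sqrt5\\ \hline
\Q(\sqrt6)&1/4&1/3,\ 2/3&-2/3&1/\sqrt2,\ \ -1/\sqrt2\\ \hline
\end{array}
$$
\caption{\label{tab:sines}Sides in Model N with simple zeros and $-1<\Nm(r)<0$. Here $I=(k-2)/(r^\sigma/r-1)$.}
\end{table}

Only two pairs of sides over the same field satisfy~\eqref{eq:I} and~\eqref{eq:norms}. In the first, both sides are given by the first row, so they are isomorphic. In the second, $(\varphi,\psi)$ is $(\pi/12,\pi/4)$ on $Y_0$ and $(5\pi/12,3\pi/4)$ on $Y_1$. We rule this pair out at order $h^2$. Here $m_0=m_1=2m$, $d_0=d_1=-1$, and
$$
k_0=4+2\sqrt3,\qquad a_0=2+2\sqrt3,\qquad b_0^*=3+\tfrac32\sqrt3,\qquad x_0=-3-\sqrt3 .
$$
The values on $Y_1$ are the conjugates of these.

Take $\beta=\alpha$. By~\eqref{eq:transmit}, \eqref{eq:source} and~\eqref{eq:geven}, $g_0^{\odd}=h^2G_0+o(h^2)$. The principal part of $G_0$ at $(0,1)$ is $C_0w^{-2}+x_0b_1^*w^{-1}$, where $C_0=-x_1a_1/4=3-2\sqrt3$. Since $v/f^2=w^{-2}+(2-k/2)w^{-1}+O(1)$, we have
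$$
G_0=C_0\frac v{f^2}+A_0\frac vf+B_0\frac v{1-f},\qquad
A_0=x_0b_1^*+\Big(\frac{k_0}2-2\Big)C_0=\frac{9\sqrt3-21}2 .
$$
As $G_0$ vanishes at the zeros of $\omega$, $B_0=A_0$. The residue of $G_0\omega$ at a branch of the node is then
$$
-(C_0+2A_0)=18-7\sqrt3 .
$$
The same formulas with the indices exchanged give $18+7\sqrt3$ on $Y_1$. But~\eqref{eq:edge} forces these residues to be equal, because $m_0\Nm(r_0)=m_1\Nm(r_1)$. This contradiction proves Proposition~\ref{prop:exceptional}. \qed

\end{document}
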